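# Aronson bounds for arbitrary stable jump measures: a proof of the Kassmann–Kim–Kumagai conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kassmann, Kim and Kumagai conjectured that if the jump measure of a symmetric Markov process is comparable to a nondegenerate stable Lévy measure, then its heat kernel is comparable to the stable density. We prove this for every spectral measure, with a constant that does not depend on the spectral measure. The theorem also allows time-dependent measurable coefficients, mixed orders and a hypoelliptic linear drift. In particular, it gives sharp two-sided bounds for kinetic equations with rough nonlocal diffusion.

## 1. Introduction

Let $\nu$ be a symmetric Lévy measure on $\mathbb R^d$ and $A$ a real $d\times d$ matrix. Let $a$ be a Borel function with
$$a(t,x,y)=a(t,y,x)\in[\Lambda^{-1},\Lambda].$$
We study
$$\partial_tu+Ax\cdot\nabla u=\mathrm{p.v.}\!\int\big(u(t,x+h)-u(t,x)\big)\,a(t,x,x+h)\,\nu(dh).\tag{1}$$
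Write $\Gamma_a(t,x;s,y)$ for the kernel of the solution operator $u(s)\mapsto u(t)$, and $\Gamma_1$ for the kernel when $a\equiv1$. If $A=0$, then $\Gamma_1=p_{t-s}(x-y)$, where $p_t$ is the density of the Lévy process with Lévy measure $\nu$.

**Conjecture** ([KKK, Introduction]). *Let $Z$ be a nondegenerate $\alpha$-stable process in $\mathbb R^d$ with Lévy measure $\nu$. Let $X$ be a symmetric Markov process whose Dirichlet form has a symmetric jump intensity comparable to that of $Z$. Then the heat kernels of $X$ and $Z$ are comparable.*

### Previous results

- Chen and Kumagai [CK1] proved the case $\nu=|h|^{-d-\alpha}dh$, after work of Bass and Levin [BL] on lattices. Isotropic kernels of mixed order are treated in [CK2].
- For $\nu$ carried by the coordinate axes, Xu [Xu] proved the lower bound and Kassmann, Kim and Kumagai [KKK] proved the upper bound. Kim and Wang [KiW] allowed a more general one-dimensional profile, the same on each axis.
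- Kang [Ka] treated kernels supported in cones. Kang and Kassmann [KK] combined jumps along axes with diffusion in the remaining coordinates. We do not consider a diffusion part.
- For time-dependent kernels dominated by $|h|^{-d-\alpha}$, upper bounds are in [MM, KaW].
- For the kinetic equation with isotropic jumps in velocity, Hou and Zhang [HZ] proved two-sided bounds for translation-invariant jump kernels. Auscher and Niebel [AN] recently proved the upper bound for rough coefficients.

The two-sided results above use an explicit formula for the size of $\Gamma_1$. For a general spectral measure, the decay of $p_t$ depends on direction in an irregular way [Wa]. To my knowledge the conjecture has remained open.

### New results

Let $\nu^{(\lambda)}$ be the image of $\nu$ under $h\mapsto\lambda h$. We assume that, for some $0<\alpha_1\le\alpha_2<2$ and $K\ge1$,
$$K^{-1}\lambda^{\alpha_1}\nu\le\nu^{(\lambda)}\le K\lambda^{\alpha_2}\nu\qquad(\lambda\ge1).\tag{W}$$
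Every $\alpha$-stable Lévy measure satisfies (W) with $K=1$ and $\alpha_1=\alpha_2=\alpha$. We also assume the Kalman condition
$$\operatorname{span}\{A^kh:\ h\in\operatorname{supp}\nu,\ 0\le k<d\}=\mathbb R^d.\tag{H}$$
For $A=0$, this says that $\nu$ is nondegenerate.

**Theorem 1.** *Assume (W) and (H). The Cauchy problem for (1) is well posed in $L^2$, its solution operators have kernels, and for all $s<t$ and almost all $(x,y)$,*
$$C^{-1}\,\Gamma_1(t,x;s,y)\le\Gamma_a(t,x;s,y)\le C\,\Gamma_1(t,x;s,y).$$
*The constant depends only on $d,\alpha_1,\alpha_2,K,\Lambda$ and an upper bound for $(t-s)\rho(A)$, where $\rho(A)$ is the spectral radius. In particular, it is uniform in time if $A$ is nilpotent.*

**Corollary 2.** *The conjecture holds. More precisely, let $A=0$ and let $\nu$ be symmetric, nondegenerate and $\alpha$-stable. Then $\Gamma_a$ has a version that is continuous in $(x,y)$, and*
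$$C^{-1}p_{t-s}(x-y)\le\Gamma_a(t,x;s,y)\le Cp_{t-s}(x-y)$$
*for all $s<t$ and all $x,y$, with $C=C(d,\alpha,\Lambda)$. Moreover, with constants that may depend on $\nu$,*
$$p_t(x)\asymp t^{-d/\alpha}\sum_{k=0}^d t^k\big(\mathbf 1_{\{|h|>t^{1/\alpha}\}}\nu\big)^{*k}\Big(B\big(x,(d+1)t^{1/\alpha}\big)\Big).\tag{2}$$

**Corollary 3.** *Let $0<\alpha<2$, and let $a(t,x,v,v')\in[\Lambda^{-1},\Lambda]$ be Borel and symmetric in $(v,v')$. The fundamental solution of*
$$\partial_tf+v\cdot\nabla_xf=\mathrm{p.v.}\!\int_{\mathbb R^n}\frac{f(t,x,v')-f(t,x,v)}{|v-v'|^{n+\alpha}}\,a(t,x,v,v')\,dv'$$
*satisfies, almost everywhere and with constants depending only on $n,\alpha,\Lambda$,*
$$\Gamma_a(t,x,v;s,y,w)\asymp\frac{\tau^{-n-2n/\alpha}}{(1+|X|+|V|)^{n+\alpha}}\int_0^1\frac{dr}{(1+|X-rV|)^{n+\alpha}}.$$
*Here $\tau=t-s$, $X=\tau^{-1-1/\alpha}(x-y-\tau w)$ and $V=\tau^{-1/\alpha}(v-w)$.*

The upper bound in Corollary 3 is the theorem of [AN], and the lower bound is new. Theorem 1 also covers singular velocity jumps, Kolmogorov chains of any length, and rough versions of $\sum_i(-\partial_i^2)^{s_i}$ with different orders $s_i\in(0,1)$.

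### Method

We start from the scheme of Baadi [Ba], which builds on Hofmann and Kim [HK]. One constructs the solution operators variationally, conjugates them by Davies' exponential weights, and proves an $L^2\to L^\infty$ bound. Duality and the Chapman–Kolmogorov identity then give a kernel with pointwise decay. No Hölder estimate or Harnack inequality is needed. This matters here, because the Harnack inequality can fail for singular $\nu$.

We apply this scheme to the small jumps and restore the large jumps by Meyer's decomposition [Me], as in [HZ, AN]. Two further arguments complete the proof.

1. A convex-geometric lemma shows that any number of large jumps is dominated by at most $d$ large jumps. This replaces an explicit formula for $\Gamma_1$.
2. The $L^2$ distance and the relative entropy between the rough and constant-coefficient evolutions are controlled by dissipation. This replaces the Nash and Poincaré inequalities.

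## 2. The solution operators

All functions are real. Let $(m_t)$ be a Borel family of symmetric Lévy measures with $\sup_t\int(1\wedge|h|^2)\,m_t(dh)<\infty$. Put $\nabla_hu(x)=u(x+h)-u(x)$ and
$$\mathcal E^a_t(u,v)=\frac12\iint\nabla_hu\,\nabla_hv\;a(t,x,x+h)\,m_t(dh)\,dx.$$
A *weak solution* on $[s,T]$ with datum $f\in L^2$ is a function $u\in L^2((s,T)\times\mathbb R^d)$ such that $\int_s^T\mathcal E_t^1(u,u)\,dt<\infty$ and
$$\int_s^T\big(-\langle u,\partial_t\zeta\rangle+\mathcal E_t^a(u,\zeta)\big)dt=\langle f,\zeta(s)\rangle\qquad\text{for all }\zeta\in C_c^\infty([s,T)\times\mathbb R^d).$$
Weak solutions of (1) are defined in the same way, with the drift moved onto $\zeta$. Section 3 removes the drift.

If $m_t$ is replaced by $\mathbf 1_{\{|h|>\varepsilon\}}m_t$, the generator is bounded on every $L^p$ and self-adjoint on $L^2$. It becomes positivity preserving after adding a constant. Picard iteration therefore gives solution operators $P_\varepsilon(t,s)$ that are positive, preserve integrals and contract every $L^p$.

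**Lemma 4.** *For each $f\in L^2$ there is a unique weak solution $u(t)=P(t,s)f$. It lies in $C([s,T];L^2)$, and $P_\varepsilon(t,s)f\to P(t,s)f$ in $L^2$ for every $t$. If $u,v$ are weak solutions with coefficients $a,b$, and $z=u-v$, then*
$$\tfrac12\|z(t)\|_2^2-\tfrac12\|z(s)\|_2^2=\int_s^t\big(\mathcal E_r^b(v,z)-\mathcal E_r^a(u,z)\big)dr.\tag{3}$$

*Proof.* We have $\mathcal E_t^1(u,u)=\int\psi_t|\hat u|^2$, where
$$\psi_t(\xi)=\int(1-\cos\xi\cdot h)\,m_t(dh)\le C(1+|\xi|^2).$$
Thus spatial test functions in $H^1$ are allowed. Let $\Pi_R$ be the Fourier projection onto $\{|\xi|\le R\}$. For a weak solution $u$, we get $\Pi_Ru\in H^1((s,T);L^2)$, $\Pi_Ru(s)=\Pi_Rf$ and
$$\langle\partial_t\Pi_Ru,\varphi\rangle=-\mathcal E_t^a(u,\Pi_R\varphi).$$
Hence, with $\Pi=\Pi_{R'}-\Pi_R$ and $R'>R$,
$$\|\Pi u(t)\|_2^2=\|\Pi f\|_2^2-2\int_s^t\mathcal E_r^a(u,\Pi u)\,dr.$$
By Cauchy–Schwarz and dominated convergence, this tends to zero uniformly in $t$ as $R\to\infty$. So $u\in C([s,T];L^2)$. Differentiating $\|\Pi_Rz\|_2^2$ and letting $R\to\infty$ gives (3), and with it uniqueness.

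For existence, put $u_\varepsilon(r)=P_\varepsilon(r,s)f$ and $F_\varepsilon=\mathbf 1_{\{|h|>\varepsilon\}}\nabla_hu_\varepsilon$. Then
$$\|u_\varepsilon(t)\|_2^2+\int_s^t\!\iint F_\varepsilon^2\,a\,m_r(dh)\,dx\,dr=\|f\|_2^2.$$
Along a subsequence, $u_\varepsilon\rightharpoonup u$ and $F_\varepsilon\rightharpoonup F$ in the corresponding $L^2$ spaces. Restricting to $\{|h|>\delta\}$ for each $\delta>0$ shows that $F=\nabla_hu$. So $u$ is a weak solution, and by uniqueness the whole family converges weakly.

The equation tested against a fixed $\varphi\in H^1$ gives $u_\varepsilon(t)\rightharpoonup u(t)$ for every $t$. The last display, lower semicontinuity and (3) with $v=0$ give $\limsup\|u_\varepsilon(t)\|_2\le\|u(t)\|_2$. Hence the convergence is strong. ∎

The following properties pass to the limit.

- The operators $P(t,s)$ are positive and contract every $L^p$.
- For $s<r<t$ we have $P(t,s)=P(t,r)P(r,s)$.
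- The adjoints are the solution operators of the time-reversed equation.
- For $a\equiv1$, $P(t,s)$ is convolution with the symmetric infinitely divisible law with Lévy measure $\int_s^tm_r\,dr$.

## 3. Normalisation

From now on, $c,C>0$ depend only on the parameters in Theorem 1. The constants $c_R,C_R$ may also depend on $R$. We write $B_R=B(0,R)$.

Translate time so that the interval in Theorem 1 is $[0,T]$. The function $(r,x)\mapsto u(Tr,e^{TrA}x)$ solves a driftless equation on $[0,1]$. Its coefficient is again symmetric with values in $[\Lambda^{-1},\Lambda]$, and its jump measures are
$$\nu_r=T\,(e^{-TrA})_\#\nu.$$
This substitution is a bijection between weak solutions, so Lemma 4 gives well-posedness. Both this substitution and any fixed linear change of $x$ transform $\Gamma_a$ and $\Gamma_1$ in the same way.

For an interval $J\subset[0,1]$ put $\nu_J=\int_J\nu_r\,dr$, and set
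$$Q_r(\xi)=\int\big(1\wedge(\xi\cdot h)^2\big)\nu_r(dh),\qquad Q_J=\int_JQ_r\,dr.$$
All the measures $\nu_r$ and $\nu_J$ satisfy (W). For any measure satisfying (W), we also have
$$K^{-1}\lambda^{\alpha_2}\nu\le\nu^{(\lambda)}\le K\lambda^{\alpha_1}\nu\qquad(0<\lambda\le1).\tag{W$'$}$$

**Lemma 5.** *After a linear change of $x$, for all unit vectors $\xi$, all $r\in[0,1]$ and all intervals $J\subset[0,1]$,*
$$Q_r(\xi)\le C,\qquad Q_J(\xi)\ge c|J|^{2d-1}.\tag{N}$$

*Proof.* The function $g(r)=\xi\cdot e^{-TrA}h$ solves a monic linear ODE of order $d$ with constant coefficients. These coefficients are bounded in terms of $d$ and $T\rho(A)$. For $r_0\in J$ put $n_J=\sum_{k<d}|J|^k|g^{(k)}(r_0)|$. Then
$$\sup_J|g|\le Cn_J,\qquad \frac1{|J|}\int_Jg^2\ge cn_J^2.$$
To see this, rescale $J$ to unit length and use compactness of the set of coefficients, base points and normalised Cauchy data.

Let $g_*=\sup_{[0,1]}|g|$. Then $n_J\ge|J|^{d-1}n_{[0,1]}\ge c|J|^{d-1}g_*$. If $g_*>0$, we also have $1\wedge g^2\ge(g/g_*)^2(1\wedge g_*^2)$. Hence $\int_J(1\wedge g^2)\ge c|J|^{2d-1}(1\wedge g_*^2)$. Integration in $h$ gives
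$$Q_J(\xi)\ge c|J|^{2d-1}\sup_{r\in[0,1]}Q_r(\xi)\qquad(\xi\in\mathbb R^d).\tag{4}$$
This inequality is invariant under linear changes of variables.

The function $Q=Q_{[0,1]}$ is continuous. It is positive away from $0$ by (H), and it tends to infinity by (W). So $\{Q\le1\}$ is a compact symmetric neighbourhood of $0$. By John's theorem, we may assume that its convex hull lies between $\overline B_1$ and $\overline B_{\sqrt d}$.

The function $\sqrt Q$ is subadditive and nondecreasing along rays. By Carathéodory's theorem, $Q\le(d+1)^2$ on the convex hull. For $|\xi|=1$ we also have $1\le Q(\sqrt d\,\xi)\le dQ(\xi)$. Thus $1/d\le Q\le(d+1)^2$ on the unit sphere, and (4) gives (N). ∎

Split the jumps into small and large ones:
$$\mu_r=\mathbf 1_{\{|h|\le1\}}\nu_r,\qquad\beta_r=\mathbf 1_{\{|h|>1\}}\nu_r.$$
Define $\mu_J$ and $\beta_J$ by integration over $J$. By (N), there is a constant $M$ with
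$$\int|h|^2\mu_r(dh)+\beta_r(\mathbb R^d)\le\sum_iQ_r(e_i)\le M.$$
Put
$$\beta=\beta_{[0,1]},\qquad\Phi(x)=\sum_{k=0}^d\beta^{*k}\big(B(x,d+1)\big),$$
where $\beta^{*0}=\delta_0$. Theorem 1 follows by applying the next proposition to $a$ and to $1$.

**Proposition 6.** *For the driftless equation with jump measures $\nu_r$ satisfying (W) and (N), the kernel exists and*
$$c\,\Phi(x-y)\le\Gamma_a(1,x;0,y)\le C\,\Phi(x-y)\quad\text{a.e.}$$

Sections 4–7 prove this proposition. Its hypotheses are invariant under $r\mapsto1-r$. Every estimate for solution operators below therefore also holds for their adjoints.

## 4. Geometry of the jump measure

Put $\tau_0=1/(4(d+1))$. For vectors $h_1,\dots,h_d$, let
$$\mathcal P(h_1,\dots,h_d)=\Big\{\sum u_ih_i:\ |u_i|\le1\Big\}.$$

**Lemma 7.** *There is a constant $R_1\ge1$ such that the set*
$$G=\{(h_1,\dots,h_d):\ |h_i|\le R_1,\ |\det(h_1,\dots,h_d)|\ge1\}$$
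*satisfies $\beta_J^{\otimes d}(G)\ge c$ whenever $|J|\ge\tau_0$. On $G$ we have $\mathcal P(h_1,\dots,h_d)\supset B_\delta$, where $\delta=R_1^{1-d}$.*

*Proof.* For $|\xi|=1$, (N) and (W) give
$$c\le Q_J(\xi)=\int_0^12u\,\nu_J(|\xi\cdot h|>u)\,du\le\frac{2K}{2-\alpha_2}\,\nu_J(|\xi\cdot h|>1).$$
By (W′), $\nu_J(|h|>R_1)\le KMR_1^{-\alpha_1}$. So for $R_1$ large,
$$\beta_J(|\xi\cdot h|>1,\ |h|\le R_1)\ge c\qquad\text{for every unit vector }\xi.$$
Choose $h_1,\dots,h_d$ successively, each time taking $\xi$ orthogonal to the vectors already chosen. Each $h_i$ then has distance greater than $1$ from the span of its predecessors. Fubini's theorem gives the first claim. The second follows from Cramer's rule and Hadamard's inequality. ∎

**Lemma 8 (at most $d$ large jumps matter).** *For all $n\ge0$, $R\ge1$ and $x\in\mathbb R^d$,*
$$\beta^{*n}(B(x,R))\le C^{n+1}R^{4d}\,\Phi(x).$$

*Proof.* Let $U,U_1,U_2,\dots$ be independent and uniform on $[-1,1]$. For $L\ge1$, let $\varrho_L$ be the image of $\beta\otimes\operatorname{law}(U)$ under $(h,u)\mapsto Luh$. By symmetry, $\varrho_L=\int_0^1\beta^{(Lu)}du$.

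For $u\le1$, the measures $\beta^{(u)}$ and $\nu_{[0,1]}^{(u)}$ agree on $\{|h|>1\}$. So (W′) gives $\beta^{(u)}\ge K^{-1}u^2\beta$, and therefore
$$\beta\le3K\varrho_1.\tag{5}$$
On $\{|h|>1\}$ we have $\varrho_L\le KL^2\beta$. The rest of $\varrho_L$ lies in $\overline B_1$ and has mass at most $M$. Expanding the convolution power gives
$$\varrho_L^{*d}(B(x,1))\le CL^{2d}\Phi(x).\tag{6}$$

Let $\ell=n+d$. Fix $h_1,\dots,h_\ell$ with $(h_1,\dots,h_d)\in G$. As in the construction of an Auerbach basis, choose a $d$-element set $I\subset\{1,\dots,\ell\}$ that maximises $|\det(h_i)_{i\in I}|$. Put $\mathcal P_I=\mathcal P((h_i)_{i\in I})$.

By Cramer's rule and maximality, every $h_j$ lies in $\mathcal P_I$. In particular $B_\delta\subset d\,\mathcal P_I$. The random vector $Y=\sum_{j\le\ell}U_jh_j$ takes values in $\ell\,\mathcal P_I$. Its density is at most $1/|\mathcal P_I|$, since $\sum_{i\in I}U_ih_i$ is uniform on $\mathcal P_I$.

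Set
$$R'=R+dR_1,\qquad L=\ell+d(R'+1)/\delta.$$
If $\mathbb P(Y\in B(x,R'))>0$, then $B(x,1)\subset L\mathcal P_I$, and consequently
$$\mathbb P\big(Y\in B(x,R')\big)\le\frac{|B_{R'}|}{|\mathcal P_I|}=(LR')^d\;\mathbb P\Big(L\sum_{i\in I}U_ih_i\in B(x,1)\Big).$$
Since $|\sum_{j\le d}U_jh_j|\le dR_1$, we obtain in all cases
$$\mathbb P\Big(\sum_{j>d}U_jh_j\in B(x,R)\Big)\le(LR')^d\sum_{|I'|=d}\mathbb P\Big(L\sum_{i\in I'}U_ih_i\in B(x,1)\Big).$$
Integrate against $\beta^{\otimes\ell}$ over $G\times(\mathbb R^d)^n$, and drop the restriction to $G$ on the right. By Lemma 7,
$$c\,\varrho_1^{*n}(B(x,R))\le(LR')^d\,\ell^dM^n\,\varrho_L^{*d}(B(x,1)).$$
Now use (5) and (6), together with $R'\le CR$ and $L\le C\ell R$. ∎

Let $q_J$ be the symmetric infinitely divisible law with Lévy measure $\mu_J$. Put $N=d(2d-1)/\alpha_1$.

**Lemma 9.** *The law $q_J$ has a density, and $\|q_J\|_\infty\le C|J|^{-N}$. If $|J|\ge\tau_0$, then $q_J\ge c_R$ on $B_R$ for every $R$.*

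*Proof.* Let $\psi_J(\xi)=\int(1-\cos\xi\cdot h)\,\nu_J(dh)$. Since $1-\frac{\sin z}z\ge\frac17(1\wedge z^2)$, (W′) gives
$$Q_J(\xi)\le7\int_0^1\psi_J(u\xi)\,du\le7K\psi_J(\xi).$$
By (W) and (N), $\psi_J(\xi)\ge c|J|^{2d-1}|\xi|^{\alpha_1}$ for $|\xi|\ge1$. The characteristic function of $q_J$ is positive and at most $e^{2M-\psi_J}$. Fourier inversion gives the upper bound.

For the lower bound, let $\sigma$ be the image of $K^{-1}\mathbf 1_{\{|h|\le R_1\}}\beta_J\otimes\operatorname{law}(U)$ under $(h,u)\mapsto uh/R_1$. Its mass $|\sigma|$ is at most $M$, and $\sigma\le\mu_J$ by (W′). Lemma 7 gives $\sigma^{*d}\ge c\mathbf 1_{B_{\delta/R_1}}dx$. Hence, for some $n=n(R)$,
$$\sigma^{*n}\ge c_R\mathbf 1_{B_{R+\sqrt{2M}}}\,dx.$$
Let $\pi$ be the symmetric infinitely divisible law with Lévy measure $\mu_J-\sigma$. Its second moment is at most $M$, so $\pi(B_{\sqrt{2M}})\ge1/2$. The claim follows from
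$$q_J=e^{-|\sigma|}\sum_{k\ge0}\frac{\sigma^{*k}*\pi}{k!}.\qquad∎$$

## 5. Small jumps: upper bounds

For $0\le s<t\le1$, let $S(t,s)$ be the solution operator with coefficient $a$ and jump measures $\mu_r$. Let $S_\varepsilon(t,s)$ be its approximations from Section 2. In this section and the next, the forms $\mathcal E$ use the measures $\mu_r$, and $\tau=t-s$.

**Lemma 10.** $\|S(t,s)\|_{1\to\infty}\le C\tau^{-N}$.

*Proof.* Let $f\in L^1\cap L^2$, $u(r)=S(r,s)f$ and $F(r)=\|u(r)\|_2^2$. Fix $s\le r<r'\le t$. On $[r,r']$, let $v$ solve the equation with coefficient $1$ and datum $u(r)$, and put $z=u-v$. By (3),
$$\tfrac12\big(\|z\|_2^2\big)'=-\mathcal E^1(z,z)-\mathcal E^{a-1}(u,z)\le\frac{\Lambda^2}4\mathcal E^1(u,u)\le\frac{\Lambda^3}4\mathcal E^a(u,u).$$
Since $F'=-2\mathcal E^a(u,u)$, we get $\|z(r')\|_2^2\le\frac{\Lambda^3}4(F(r)-F(r'))$. By Lemma 9,
$$\|v(r')\|_2^2\le\|q_{[r,r']}\|_2^2\,\|u(r)\|_1^2\le C(r'-r)^{-N}\|f\|_1^2.$$
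Using $F(r')\le2\|v(r')\|_2^2+2\|z(r')\|_2^2$, we obtain the hole-filling inequality
$$F(r')\le\theta F(r)+C(r'-r)^{-N}\|f\|_1^2,\qquad\theta=\frac{\Lambda^3}{2+\Lambda^3}<1.$$
Choose $\lambda\in(0,1)$ with $\lambda^N>\theta$, and iterate along $r_k=s+\lambda^k\tau$. As $F$ is bounded, this gives $F(t)\le C\tau^{-N}\|f\|_1^2$.

The same bound for the adjoint gives $\|S(t,s)\|_{2\to\infty}\le C\tau^{-N/2}$. Compose the two bounds at the midpoint of $[s,t]$. ∎

By the Dunford–Pettis theorem, $S(t,s)$ has a kernel $k_{t,s}(x,y)\in[0,C\tau^{-N}]$. Its integral in either variable is at most $1$.

**Lemma 11.** *Almost everywhere,*
$$k_{t,s}(x,y)\le C\tau^{-N}e^{-|x-y|},\tag{7}$$
$$\int k_{t,s}(x,y)\,dy=1,\qquad\int k_{t,s}(x,y)\,e^{|x-y|}\,dy\le C_0.\tag{8}$$
*The statements in (8) also hold for integration in $x$. The constant $C_0$ does not depend on $\tau$.*

*Proof.* Let $\phi$ be bounded and $\gamma$-Lipschitz, with $\gamma\ge1$. Put $T_\phi(t,s)=e^\phi S(t,s)e^{-\phi}$.

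*Step 1: Davies' estimate in $L^p$.* For $p\ge2$, $X,Y\ge0$ and $b\in\mathbb R$, we claim that
$$e^bXY^{p-1}+e^{-b}X^{p-1}Y\le(1+pb^2e^{|b|})(X^p+Y^p).\tag{9}$$
If $p|b|\ge1$, use $XY^{p-1}+X^{p-1}Y\le X^p+Y^p$ and $e^{|b|}\le1+|b|e^{|b|}$. If $p|b|<1$, Young's inequality gives
$$e^bXY^{p-1}\le\frac{e^{pb/2}}pX^p+\frac{e^{p'b/2}}{p'}Y^p.$$
Add the same inequality with $(b,X,Y)$ replaced by $(-b,Y,X)$, and use $e^z\le1+z+z^2$ for $|z|\le1$. The terms linear in $b$ cancel, and (9) follows.

Let $0\le f\in L^1\cap L^\infty$ and $v(r)=e^\phi S_\varepsilon(r,s)e^{-\phi}f$. Apply (9) with $X=v(x)$, $Y=v(x+h)$ and $b=\nabla_h\phi(x)$. With the $\varepsilon$-truncated form, this gives
$$\frac d{dr}\|v\|_p^p=-p\,\mathcal E_r^a(e^{-\phi}v,e^\phi v^{p-1})\le p^2\Lambda M\gamma^2e^\gamma\|v\|_p^p.$$
By Grönwall's and Fatou's lemmas,
$$\|T_\phi(t,s)\|_{p\to p}\le\exp(p\Lambda M\gamma^2e^\gamma\tau).\tag{10}$$

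Suppose in addition that $f$ has compact support. Taking $p=2$ and $\phi=|x|\wedge j$ with $j\to\infty$ bounds $\|e^{|x|}S_\varepsilon(t,s)f\|_2$ uniformly in $\varepsilon$. Thus $S_\varepsilon f\to Sf$ in $L^1$. So $S$ preserves integrals, and likewise $S^*$. This proves the identity in (8).

*Step 2: the weighted $L^2\to L^\infty$ bound.* We iterate at the level of operators, as in [CKS, AN]. For $f\ge0$, Cauchy–Schwarz gives $(T_\phi f)^2\le(T_{2\phi}f)(Sf)$. Hölder's inequality gives $\|Sf\|_\infty\le(C\tau^{-N})^{1/p}\|f\|_p$. With (10), we obtain
$$\|T_\phi(t,s)\|_{p\to2p}\le(C\tau^{-N})^{1/(2p)}\exp(Cpe^{3\gamma}\tau).$$
Apply this with $p=2^j$ on consecutive intervals of length $3\cdot4^{-j}\tau$, for $j\ge1$. Their right endpoints $t_j$ increase to $t$. Multiplying the bounds gives, for every $j$,
$$\|T_\phi(t_j,s)f\|_{2^{j+1}}\le C\tau^{-N/2}\exp(Ce^{3\gamma}\tau)\|f\|_2.$$
Pair with a function in $L^1\cap L^\infty$ and let $j\to\infty$, using continuity in $L^2$. This gives the same bound for $\|T_\phi(t,s)f\|_\infty$.

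*Step 3: duality.* Step 2 also applies to $T_\phi^*=e^{-\phi}S^*e^\phi$. Composing at the midpoint gives
$$e^{\phi(x)-\phi(y)}k_{t,s}(x,y)\le C\tau^{-N}\exp(Ce^{3\gamma}\tau)\quad\text{a.e.}$$
Take $\gamma=2+\frac13\log(1/\tau)$. Let $\phi$ range over the countable family $\gamma(|\cdot-z|\wedge j)$, with $z\in\mathbb Q^d$ and $j\in\mathbb N$. We obtain
$$k_{t,s}(x,y)\le C\,\tau^{|x-y|/3-N}e^{-2|x-y|}.$$
This implies (7). It also gives $k_{t,s}(x,y)\le Ce^{-2|x-y|}$ for $|x-y|\ge3N$. The region $|x-y|<3N$ contributes at most $e^{3N}$ to the second integral in (8). ∎

## 6. Small jumps: the lower bound

The next lemma compares two evolutions in relative entropy. For estimates in this spirit for diffusions, see [BRS].

**Lemma 12.** *Let $f$ be a bounded probability density with finite first moment. Put $u=S(t,s)f$ and $w=q_{[s,t]}*f$. Then*
$$\int\Big(w\log\frac wu-w+u\Big)\le8\Lambda^2\Big(1+\log(1+\|f\|_\infty)-\int w\log w\Big).$$

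*Proof.* We first show that, for $U_1,U_2,W_1,W_2>0$ and $a\in[\Lambda^{-1},\Lambda]$,
$$(W_2-W_1)\log\frac{U_2}{U_1}+a\,(U_2-U_1)\Big(\frac{W_2}{U_2}-\frac{W_1}{U_1}\Big)\le8\Lambda^2(W_2-W_1)\log\frac{W_2}{W_1}.\tag{11}$$
By symmetry, assume $\ell=\log(W_2/W_1)\ge0$. Put $b=\log(U_2/U_1)$. The left side equals $b(W_2-W_1)+aD$, where
$$D=(1-e^{-b})W_2-(e^b-1)W_1\le b(W_2-W_1).$$
This proves (11) when $b\le4\Lambda\ell$. If $b>4\Lambda\ell$, then $b-\ell\ge b/2$, so
$$D=-W_2(1-e^{-b})(e^{b-\ell}-1)\le-W_2(1-e^{-b/2})(e^{b/2}-1)\le-W_2b^2/4.$$
In this case we also have $b(W_2-W_1)\le b\ell W_2\le W_2b^2/(4\Lambda)$. The left side of (11) is then nonpositive, which proves (11).

Let $u_\varepsilon$ and $w_\varepsilon$ solve the $\varepsilon$-truncated equations with coefficients $a$ and $1$, both with datum $f$. Fix $\eta\in(0,1]$, and put $U=u_\varepsilon+\eta$ and $W=w_\varepsilon+\eta$. Define
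$$H=\int\Big(W\log\frac WU-W+U\Big),\qquad F_\eta(z)=\int_0^z\log(1+\zeta/\eta)\,d\zeta.$$
The integrand of $H$ and the function $F_\eta(w_\varepsilon)$ are nonnegative and smooth in $(u_\varepsilon,w_\varepsilon)\in[0,\|f\|_\infty]^2$. Both vanish to second order at the origin. We may therefore differentiate their integrals in time. With the truncated forms, (11) gives
$$\begin{aligned}H'&=-\mathcal E^1(W,\log W)+\mathcal E^1(W,\log U)+\mathcal E^a(U,W/U)\\&\le8\Lambda^2\,\mathcal E^1(W,\log W)=-8\Lambda^2\Big(\int F_\eta(w_\varepsilon)\Big)'.\end{aligned}$$
Integrate in time, using $H(s)=0$. Then let $\varepsilon\to0$, using Lemma 4 and Fatou's lemma:
$$\int\Big((w+\eta)\log\frac{w+\eta}{u+\eta}-w+u\Big)\le8\Lambda^2\Big(\int F_\eta(f)-\int F_\eta(w)\Big).$$
We have $z\log z-z\le F_\eta(z)+z\log\eta\le z\log(1+z)$ and $\int f=\int w=1$. So the right side is at most the bound in the statement. Let $\eta\to0$ and use Fatou's lemma again. ∎

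**Lemma 13.** *If $t-s\ge1/(d+1)$, then for every $R\ge1$ we have $k_{t,s}(x,y)\ge c_R$ for almost all $(x,y)$ with $|x-y|<R$.*

*Proof.* Let $m$ be the midpoint of $[s,t]$ and $r$ the midpoint of $[s,m]$. Then $r-s=m-r\ge\tau_0$. Let $f_0,g_0$ be bounded probability densities supported in a ball $B(z,R)$. Put
$$f=S(r,s)f_0,\qquad u=S(m,r)f,\qquad w=q_{[r,m]}*f.$$
By Lemma 11, $f$ is a probability density with $f\le C$ and $\int|x-z|f\le R+C_0$. It follows that $u,w\le C$ and $\int|x-z|w\le C_R$.

At least half the mass of $f$ lies in $B(z,2(R+C_0))$. So Lemma 9 gives $w\ge c_R$ on $B(z,1)$. The elementary inequality
$$-w\log w\le w|x-z|+e^{-1-|x-z|}$$
shows that the right side in Lemma 12 is at most $C_R$.

The integrand on the left in Lemma 12 is nonnegative. On $B(z,1)$ it is at least $c_R\log^-u-C$. We obtain a bound of the type of Nash's $G$-bound:
$$\int_{B(z,1)}\log u\ge-C_R.$$
By time reversal, the same holds for $\tilde u=S(t,m)^*g_0$. As in [Na, FS], Jensen's inequality now gives
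$$\langle S(t,s)f_0,g_0\rangle\ge\int_{B(z,1)}u\tilde u\ge|B_1|\exp\Big(\frac1{|B_1|}\int_{B(z,1)}(\log u+\log\tilde u)\Big)\ge c_R.$$
Since $f_0$, $g_0$ and $z$ are arbitrary, the lemma follows. ∎

## 7. Proof of Proposition 6 and Theorem 1

Put $\kappa=\Lambda M$ and
$$V_rf(x)=\kappa f(x)+\int\nabla_hf(x)\,a(r,x,x+h)\,\beta_r(dh).$$
For $f\ge0$,
$$\Lambda^{-1}\beta_r*f\le V_rf\le(\Lambda\beta_r+\kappa\delta_0)*f.\tag{12}$$
The full generator is the small-jump generator plus $V_r-\kappa$. Hence the full solution operator is
$$\Gamma_a(1,0)=e^{-\kappa}\sum_{n\ge0}\ \int_{0<r_1<\dots<r_n<1}S(1,r_n)V_{r_n}S(r_n,r_{n-1})\cdots V_{r_1}S(r_1,0)\,dr.\tag{13}$$
For the $\varepsilon$-truncations, this is the usual perturbation series for bounded generators. Its $n$-th term has norm at most $C^n/n!$ on $L^2$. So it passes to the limit by Lemma 4 and dominated convergence.

For an operator $T$ and a function $W\ge0$, write $T\preceq W$ if $Tf\le W*f$ for all $f\ge0$. Define $T\succeq W$ in the same way.

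In each product in (13), some factor $S$ corresponds to a time interval of length at least $1/(n+1)$. We start from that factor and attach the others one at a time, on the left or on the right.

**Upper bound.** Call $W$ *moderate* if $W(x+z)\le e^{|z|}W(x)$ for all $x,z$. The function $e^{-|\cdot|}$ is moderate, and convolution with a finite positive measure preserves this property.

Suppose that $T\preceq W$ with $W$ moderate. By (8), for any factor $S$,
$$ST\preceq C_0W,\qquad TS\preceq C_0W.$$
By (12), both $V_rT$ and $TV_r$ are $\preceq(\Lambda\beta_r+\kappa\delta_0)*W$. By (7), the starting factor is $\preceq C(n+1)^Ne^{-|\cdot|}$. So the product in (13) is
$$\preceq C(n+1)^NC_0^n\;(\Lambda\beta_{r_1}+\kappa\delta_0)*\dots*(\Lambda\beta_{r_n}+\kappa\delta_0)*e^{-|\cdot|}.$$
This expression is symmetric in $r_1,\dots,r_n$. Integration gives
$$\Gamma_a(1,0)\preceq C\sum_{n\ge0}\frac{(n+1)^NC_0^n}{n!}\,(\Lambda\beta+\kappa\delta_0)^{*n}*e^{-|\cdot|}.$$
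By Lemma 8,
$$\big(\beta^{*j}*e^{-|\cdot|}\big)(x)\le\sum_{R=1}^\infty e^{1-R}\beta^{*j}(B(x,R))\le C^{j+1}\Phi(x).$$
The $n$-th summand is therefore at most $C^{n+1}\Phi/n!$. Hence $\Gamma_a(1,0)\preceq C\Phi$. Since $\Phi$ is bounded, the Dunford–Pettis theorem gives a kernel, and this kernel satisfies the upper bound.

**Lower bound.** Put $R_0=\log(2C_0)$. By (8), each kernel $k_{t,s}$ has mass at least $1/2$ on $\{|x-y|\le R_0\}$, in either variable. Hence, for a finite positive measure $\pi$ and $R>R_0$,
$$T\succeq\pi*\mathbf 1_{B_R}\quad\Longrightarrow\quad ST,\ TS\succeq\tfrac12\,\pi*\mathbf 1_{B_{R-R_0}}.$$
All terms of (13) are positive operators, so we may keep only those with $n\le d$. By Lemma 13, the starting factor is then $\succeq c\mathbf 1_{B_R}$ with $R=d+1+dR_0$. Using the implication above and (12), the product is
$$\succeq c\,(2\Lambda)^{-n}\,\beta_{r_1}*\dots*\beta_{r_n}*\mathbf 1_{B_{d+1}}.$$
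Integrating and summing gives
$$\Gamma_a(1,x;0,y)\ge c\sum_{n=0}^d\frac{(2\Lambda)^{-n}}{n!}\,\beta^{*n}\big(B(x-y,d+1)\big)\ge c\,\Phi(x-y).$$
This proves Proposition 6, and with it Theorem 1. ∎

We record two further consequences. Since $\int V_rf=\kappa\int f$, (8) and (13) show that $\Gamma_a$ has integral $1$ in $x$. By time reversal, it also has integral $1$ in $y$. Also, Lemma 8 gives
$$\Phi(x+z)\le C(1+|z|)^{4d}\,\Phi(x).\tag{14}$$

## 8. The corollaries

**Proof of Corollary 2.** Consider a symmetric jump measure comparable to $\nu(dy-x)\,dx$. By the Radon–Nikodym theorem, it has a symmetric density $a(x,y)\in[\Lambda^{-1},\Lambda]$ with respect to that measure. The associated Dirichlet form has domain $H^{\alpha/2}$, and the orbits of its semigroup are weak solutions. So its heat kernel is $\Gamma_a$.

Theorem 1, with $K=1$ and $A=0$, gives the comparison almost everywhere, for time-dependent $a$ as well. For stable $\nu$, (N) holds on the unit time interval in the original coordinates, with constants depending on $\nu$. Proposition 6 with $a\equiv1$ and scaling give (2) almost everywhere. Continuity of $p_t$ and (14) extend (2) to every $x$.

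It remains to prove continuity of $\Gamma_a$. By the comparison, (14) and scaling, there is $c_0\in(0,1/2)$ with the following property. For almost all $x,x'$ with $|x-x'|\le r$, the probability densities
$$\Gamma_a(t,x;t-r^\alpha,\cdot)\quad\text{and}\quad\Gamma_a(t,x';t-r^\alpha,\cdot)$$
both lie between $c_0\,p_{r^\alpha}(x-\cdot)$ and $Cp_{r^\alpha}(x-\cdot)$.

Let $u(t)=\Gamma_a(t,s)f$ with $|f|\le1$. Let $\omega(t,r)$ be the essential supremum of $|u(t,x)-u(t,x')|$ over $|x-x'|\le r$. Suppose that
$$\omega(t-r^\alpha,\ell)\le H\,\big(1\vee(\ell/r)\big)^\gamma\qquad\text{for all }\ell>0.$$
Subtract $c_0\,p_{r^\alpha}(x-\cdot)$ from both densities, and couple the two remainders by their product divided by $1-c_0$. This gives
$$\omega(t,r)\le H\Big(1-c_0+C\iint\big((1\vee|y-y'|)^\gamma-1\big)p_1(y)p_1(y')\,dy\,dy'\Big).$$
The integral tends to $0$ as $\gamma\to0$. Fix $\gamma>0$ so small that the right side is at most $2^{-\gamma}H$.

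Given $s<t$, take $r_j=2^{-j}r_0$ with $\sum_{j\ge0}r_j^\alpha=t-s$. Induction on $j$ gives
$$\omega(t',\ell)\le2\Big(\frac{\ell\vee r_j}{r_0}\Big)^\gamma\qquad\text{for all }\ell>0\text{ and }t'\ge s+\sum_{i<j}r_i^\alpha.$$
So $\Gamma_a(t,s)$ maps $L^\infty$ boundedly to $C^\gamma$. Composing with the $L^1\to L^\infty$ bound shows that it maps $L^1$ boundedly to $C^\gamma$. The same holds for the adjoint. The kernel therefore has a jointly Hölder continuous version, for which the bounds hold everywhere. ∎

**Proof of Corollary 3.** Take $d=2n$, $A(x,v)=(v,0)$ and $\nu=\delta_0\otimes|h|^{-n-\alpha}dh$. Extend the coefficient by $1$ to pairs of points with different positions. Then (W) and (H) hold, and $A$ is nilpotent. So Theorem 1 gives $\Gamma_a\asymp\Gamma_1$, uniformly in time. The stated two-sided estimate for $a\equiv1$ is the theorem of Hou and Zhang [HZ], in the form recorded in [AN, §1]. ∎

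**Remark (non-symmetric $Z$).** The conjecture also holds if $Z$ is only assumed strictly stable. Symmetry of the jump intensity of $X$ forces $c\bar\nu\le\nu\le C\bar\nu$, where $\bar\nu$ is the symmetrisation of $\nu$. At time $1$, the densities therefore satisfy
$$p^Z=p^{c\bar\nu}*\pi_1,\qquad p^{C\bar\nu}=p^Z*\pi_2$$
for some probability measures $\pi_1,\pi_2$. Both $p^{c\bar\nu}$ and $p^{C\bar\nu}$ are comparable to the function $\Phi$ built from $\bar\nu$. By (14), the first identity gives $p^Z\gtrsim\Phi$ and shows that $p^Z$ also satisfies (14). The second identity then gives $p^Z\lesssim\Phi$. Scaling extends the comparison to all times.

**Remark (sharpness).** Theorem 1 fails if $\alpha_2=2$ is allowed. On $\mathbb R$, the measure $\nu=(|h|^{-2}\wedge|h|^{-3})\,dh$ satisfies (W) with $\alpha_1=1$ and $\alpha_2=2$. For $A=0$ and $a\equiv2$, the kernel is $p_{2t}$. After rescaling space by $\sqrt{t\log t}$, the laws $p_t$ and $p_{2t}$ converge as $t\to\infty$ to Gaussians with different variances. They cannot be uniformly comparable.
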